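# Zero divisors among Toeplitz operators on the Bergman and Fock spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer the zero-product problem for Bergman space Toeplitz operators in the negative. There are real-valued functions $f,g\in C_c^\infty(\mathbb D)$ such that $T_f\neq0$, $T_g\ne0$ and $T_fT_g=0$ on $A^2(\mathbb D)$. The same holds on the Bergman space of every bounded domain in $\mathbb C^n$, and on the Fock space in every dimension, including the open case $n=1$. We also disprove the bicommutant conjecture of Louhichi and Rao.

## 1. Introduction

Let $H$ be the space of holomorphic functions in $L^2(\Omega,w\,dV)$, where $\Omega\subset\mathbb C^n$ is a domain and $w$ is a smooth positive weight. For $f\in L^\infty(\Omega)$, the Toeplitz operator $T_f$ is multiplication by $f$ followed by the orthogonal projection onto $H$. The Bergman space $A^2(\Omega)$ is the case $w=1$. The Fock space $F^2(\mathbb C^n)$ is the case $\Omega=\mathbb C^n$, $w=\pi^{-n}e^{-|z|^2}$.

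The *zero-product problem* asks whether $T_fT_g=0$, with $f$ and $g$ bounded, forces $f=0$ or $g=0$.

### Previous results

On the Hardy space of the circle the answer is yes. Brown and Halmos [6] proved this for two factors, and Aleman and Vukotić [3] for any finite number.

On $A^2(\mathbb D)$, Ahern and Čučković proved that the answer is yes if both symbols are harmonic [1] or if one is radial [2]. Le [9], refining Luecking's finite-rank theorem [11], treated finite products in which all symbols but one are radial. Wang and Zhao [14] treated finite products on the ball with harmonic symbols continuous up to the boundary. Çelik and Zeytuncu [8] found zero products on a special family of Reinhardt domains in $\mathbb C^2$. The problem for the disc is recorded as open in the 2026 papers [12, 14].

On the Fock space, Bauer and Le [5] gave a positive answer when one of the two symbols is radial, and found a zero product of three factors. Qin [12] found a zero product of two factors with Schwartz symbols for $n\ge2$. For $n=1$, at least one symbol in the examples of [12] is allowed to grow, and the bounded case is left open there. A positive answer for $n=1$ under a Fourier support condition is given in [13].

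A related conjecture of Louhichi and Rao [10] says that two Toeplitz operators on $A^2(\mathbb D)$ that commute with a third, non-scalar one must commute with each other. Their paper treats the case of a quasihomogeneous third symbol.

### New results

**Theorem A.** *Let $n\geq1$. Let $H$ be either $F^2(\mathbb C^n)$ or the Bergman space of a bounded domain $\Omega\subset\mathbb C^n$, possibly with a smooth positive integrable weight. Let $U$ be a nonempty open subset of the underlying domain.*

1. *There are real-valued $f,g\in C_c^\infty(U)$ such that $T_f\ne0$, $T_g\neq0$ and $T_fT_g=0$.*
2. *There are real-valued $f_1,f_2,g\in C_c^\infty(U)$ such that $T_g\neq0$ and $T_gT_{f_i}=T_{f_i}T_g=0$ for $i=1,2$, while $T_{f_1}T_{f_2}\neq T_{f_2}T_{f_1}$.*

Part 1 settles the zero-product problem on the disc, the ball, the polydisc and $F^2(\mathbb C)$. Part 2 disproves the conjecture of Louhichi and Rao.

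Both parts follow from a more general statement. From now on, $H$ is any Hilbert space of holomorphic functions on a domain $\Omega\subset\mathbb C^n$ that has continuous point evaluations, contains the polynomials, and satisfies
$$
\|z^\alpha\|\le C^{1+|\alpha|^2}\qquad(\alpha\in\mathbb N_0^n).\tag{1}
$$
For bounded $f$ with compact support in $\Omega$, define a form $[f]$ and a bounded operator $A_f$ on $H$ by
$$
[f](u,v)=\int f\,u\,\bar v\,dV,\qquad \langle A_fu,v\rangle=[f](u,v).
$$

**Theorem B.** *Every nonempty open set $U\subset\Omega$ contains an open polydisc $\Delta$ with the following property. For every $\varphi\in C_c(\Delta)$ and $\varepsilon>0$ there are $f,g\in C_c^\infty(U)$, with $g$ real-valued and not identically zero, such that*
$$
\|f-\varphi\|_\infty<\varepsilon,\qquad A_fA_g=A_gA_f=0 .
$$
*If $\varphi$ is real-valued, $f$ can be taken real-valued.*

*Proof of Theorem A from Theorem B.* The spaces in Theorem A satisfy (1), and $A_f=T_{f/w}$. It therefore suffices to prove the assertions for the operators $A_f$. By the Weierstrass approximation theorem, $A_f=0$ implies $f=0$. Part 1 follows by taking a real $\varphi\neq0$ and a small $\varepsilon$.

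For part 2, take distinct nearby points $x_1,x_2\in\Delta$. Their reproducing kernels are neither parallel nor orthogonal, so the rank-one operators $k_{x_1}\otimes k_{x_1}$ and $k_{x_2}\otimes k_{x_2}$ do not commute. These are norm limits of operators $A_{\varphi_1},A_{\varphi_2}$ with real bump functions $\varphi_i\in C_c(\Delta)$. We can thus choose $\varphi_1,\varphi_2$ so that $A_{\varphi_1}$ and $A_{\varphi_2}$ do not commute.

Apply Theorem B to $\varphi_1+i\varphi_2$, and put $f_1=\operatorname{Re}f$, $f_2=\operatorname{Im}f$. For small $\varepsilon$, the operators $A_{f_1}$ and $A_{f_2}$ do not commute. Taking adjoints gives $A_{\bar f}A_g=A_gA_{\bar f}=0$, and hence $A_{f_i}A_g=A_gA_{f_i}=0$. ∎

### The method

One feature of our construction resembles the principle used by Cao, He, Li and Shen [7]: an operator on a holomorphic function space that commutes with a group action is a multiplier, and its properties can be read from that multiplier. They apply it to Weyl translations. For the full rotation group of the disc the multiplier is a scalar Mellin transform, and its analyticity is what excludes zero products with a radial symbol.

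With the rotation group of finite order $N$, the multiplier consists of $N$ matrix blocks. For the unimodular symbol
$$
\left(\frac{1-\bar z^N}{1-z^N}\right)^m
$$
each block has rank at most one up to a very high degree. The symbol is nevertheless close to $1$ away from the unit circle, even when $m$ is much larger than $N$.

Using this symbol as a cutoff, we perturb a smooth symbol slightly so that its operator almost vanishes on the orthogonal complement of a finite-dimensional space. The accuracy can be made far better than the complexity of that space would suggest. We do this alternately to two symbols, keeping consecutive spaces orthogonal, and pass to the limit. The proof is self-contained and uses no theorem from [7].

## 2. Notation

Put $\Delta_r=\{z:\max_j|z_j|\le r\}$. After a translation and a dilation we may assume that $\Delta_9\subset U$. This only changes the constant in (1) and multiplies the operators $A_f$ by a positive number. The polydisc $\Delta$ will be the interior of $\Delta_{1/4}$. All symbols will be supported in $\Delta_{1/2}$, which has volume less than $1$.

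The letter $C$ denotes constants depending only on $n$ and $H$, which may change from line to line. The parameters $A,P,M,Q$ are integers. Until Section 6, "large" means larger than such a constant.

For a power series $u=\sum u_\alpha z^\alpha$, put $|u|_r=\sum|u_\alpha|r^{|\alpha|}$. These norms are submultiplicative. Let $\mathcal W=\{u:|u|_1<\infty\}$. Cauchy's estimates and the binomial theorem give
$$
|u|_8\le C\|u\|\quad(u\in H),\qquad\qquad
\sum_\alpha\frac{s^{|\alpha|}}{\alpha!}\,|\partial^\alpha u|_r=|u|_{r+s}.\tag{2}
$$
Here $\partial_j=\partial/\partial z_j$. For $u,v\in\mathcal W$ and smooth $h$ supported in $\Delta_{1/2}$,
$$
[\partial_jh](u,v)=-[h](\partial_ju,v),\qquad [\bar\partial_jh](u,v)=-[h](u,\partial_jv).\tag{3}
$$

A differential operator $L=\sum a_\alpha\partial^\alpha$ with coefficients in $\mathcal W$ has **size at most $k$** if its order is at most $k$ and $\sum|a_\alpha|_1\le e^k$. For such $L$ and large $k$, (2) gives
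$$
|Lu|_{3/4}\le e^k(4k)^k|u|_1\le e^{k^2}|u|_1 .\tag{4}
$$

Let $\mathcal G(M)$ be the set of smooth functions supported in $\Delta_{1/2}$ whose real partial derivatives satisfy
$$
\|D^\gamma\phi\|_\infty\le e^MM^{|\gamma|}(|\gamma|!)^2\qquad(\gamma\in\mathbb N_0^{2n}).
$$
For $1/4\le r\le1/2-1/P$ there is a radial cutoff $\theta=\theta_{r,P}$ on $\mathbb C$ with
$$
\theta=1\ \text{ for }|z|\le r+\tfrac1{2P},\qquad \theta=0\ \text{ for }|z|\ge r+\tfrac1P,\qquad
\|D^\gamma\theta\|_\infty\le(CP)^{|\gamma|}(|\gamma|!)^2 .
$$
To obtain it, convolve the indicator of a disc with a rescaled radial bump function of Gevrey order $2$.

Let $M\ge P$. By Leibniz's rule, multiplication by $\theta(z_j)$ or by one of its first derivatives maps $\mathcal G(M)$ into $\mathcal G(CM)$. So does multiplication by $u$ or $\bar u$ when $|u|_1\le C$.

## 3. A cutoff of almost finite rank

**Lemma 1.** *Let $2\le N\le m$ be integers, let $1/4\le\sigma\le1/2$, and put $\Lambda=\{0,\dots,N-2\}^n$. There are a function $G$ supported in $\Delta_\sigma$, with $|G|\le1$, and linear functionals $\ell_c^+,\ell_c^-$ on $\mathcal W$, indexed by $c\in\Lambda$, such that:*

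**(a)** *$|G-1|\le2nm\,r^N$ on $\Delta_{r\sigma}$ for $0<r<1$.*

**(b)** *$\ell_c^\pm(z^{c'})=\delta_{cc'}$ for $c,c'\in\Lambda$, and $|\ell^\pm_c(u)|\le16^{nN}m^{4n}|u|_{3/4}$.*

**(c)** *If $\ell_c^+(u)=0$ for all $c$, or if $\ell_c^-(v)=0$ for all $c$, then*
$$
|[G](u,v)|\le(2/3)^m\,|u|_{3/4}\,|v|_{3/4}.
$$

*Proof.* We begin in one variable. Put $q=1-z^N$. Let $G_0=(\bar q/q)^m$ on $\mathbb D$ and $G_0=0$ elsewhere. Since $|\bar q/q-1|=2|\sin\arg q|\le2|z|^N$, we have $|G_0-1|\le2m|z|^N$ on $\mathbb D$. Invariance under rotation by $2\pi/N$ gives
$$
[G_0](z^j,z^l)=0\quad\text{unless }j\equiv l\pmod N.\tag{5}
$$

*A recurrence.* Let $p$ be a polynomial of degree at most $(m-1)N$, and let $v$ be holomorphic near $\overline{\mathbb D}$. The function $F=\bar q^{\,m}q^{1-m}p\,\bar v$ is smooth in $\mathbb D$ and extends continuously to $\overline{\mathbb D}$. Its derivative
$$
\partial F=G_0\,\big(qp'-(m-1)q'p\big)\,\bar v
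$$
is bounded. On the unit circle $\bar q=-\bar z^Nq$, so $F=(-1)^m\bar z^{mN}qp\,\bar v$ there. This function has no positive Fourier frequencies. Green's formula on smaller discs, followed by a limit, gives
$$
\int_{\mathbb D}\partial F\,dV=\frac12\int_0^{2\pi}F(e^{it})e^{-it}\,dt=0 .
$$
Taking $p=1$ and then $p=z^{j+1}$, we obtain
$$
[G_0](z^{N-1},v)=0,\qquad
[G_0](z^{j+N},v)=-\frac{j+1}{(m-1)N-j-1}\,[G_0](z^j,v)\tag{6}
$$
for $0\le j<m-N$. In this range the fraction has modulus at most $1$.

*Diagonal entries.* Let $0\le c\le N-2$ and $s=(c+1)/N$. Put $b(x)=\prod_{i=1}^{m-1}(1+x/i)$, so that $q^{-m}=\sum_{i\ge0}b(i)z^{iN}$. Integrating term by term over $|z|<r$ and letting $r\to1$ gives
$$
[G_0](z^c,z^c)=\frac\pi N\sum_{i=0}^m(-1)^i\binom mi\frac{b(i)}{s+i}.
$$
The polynomial $(b(x)-b(-s))/(x+s)$ has degree less than $m$, so its $m$-th difference vanishes. We may therefore replace $b(i)$ by $b(-s)$. Since $\sum_i(-1)^i\binom mi/(s+i)=m!/(s(s+1)\cdots(s+m))$, we get
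$$
[G_0](z^c,z^c)=\frac{\pi}{c+1}\,\frac{\prod_{i=1}^{m-1}(1-s/i)}{\prod_{i=1}^{m}(1+s/i)}
\ge\frac{\pi}{N^2(m-1)(m+1)}\ge m^{-4}.\tag{7}
$$

*Several variables.* Put $G(z)=\prod_jG_0(z_j/\sigma)$. Then (a) holds. Let $\alpha\in\{0,\dots,m-1\}^n$, and let $c\in\{0,\dots,N-1\}^n$ be its residue modulo $N$. Applying (6) in each variable shows that $[G](z^\alpha,\cdot)=0$ if $c\notin\Lambda$. If $c\in\Lambda$, it shows that
$$
[G](z^\alpha,\cdot)=t_\alpha[G](z^c,\cdot),\qquad |t_\alpha|\le\sigma^{|\alpha|-|c|},\qquad t_c=1 .
$$
By (7), $\Gamma_c:=[G](z^c,z^c)\ge16^{-nN}m^{-4n}$ for $c\in\Lambda$. Define
$$
\ell_c^+(u)=\sum_{\substack{\alpha\in\{0,\dots,m-1\}^n\\ \alpha\equiv c\ (\mathrm{mod}\ N)}}t_\alpha u_\alpha,
\qquad
\ell_c^-(v)=\Gamma_c^{-1}\,\overline{[G](z^c,v)} .
$$
These bounds and (5) give (b). Finally,
$$
[G](u,v)=\sum_{c\in\Lambda}\Gamma_c\,\ell_c^+(u)\,\overline{\ell_c^-(v)}+\sum_{\max_j\alpha_j\ge m}u_\alpha[G](z^\alpha,v).
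$$
Since $|[G](z^\alpha,v)|\le2^{-|\alpha|}|v|_{3/4}$, this proves (c). ∎

## 4. Three auxiliary lemmas

We identify $\mathbb C^n$ with $\mathbb R^{2n}$ and expand functions supported in $\Delta_{1/2}$ in Fourier series on $[-\pi,\pi]^{2n}$. For $\xi\in\mathbb Z^{2n}$, put $\hat\phi(\xi)=(2\pi)^{-2n}\int\phi\, e^{-i\xi\cdot x}\,dV$ and $|\xi|=\max_j|\xi_j|$.

**Lemma 2.** *If $A$ is large and $\phi\in\mathcal G(A)$, then*
$$
\sum_{|\xi|\ge A^7}(1+|\xi|)^A|\hat\phi(\xi)|\le e^{-2A}.\tag{8}
$$
*Moreover, there is a polynomial $\chi$ in $z,\bar z$ of degree less than $A^8$ such that $|\phi-\chi|\le e^{-A}$ on $\Delta_1$. The moduli of its coefficients sum to at most $e^{A^8}$.*

*Proof.* Let $|\xi|\ge A^7$. Integrating by parts $4A$ times gives
$$
|\hat\phi(\xi)|\le e^A(16A^3/|\xi|)^{4A}\le e^A|\xi|^{-2A}.
$$
The sum in (8) is thus at most $(2e)^A\sum_{|\xi|\ge A^7}|\xi|^{-A}\le e^{-2A}$.

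To define $\chi$, take $\sum_{|\xi|<A^7}\hat\phi(\xi)e^{i\xi\cdot x}$ and replace each exponential by its Taylor polynomial of degree $A^8-1$. On $\Delta_1$ each Taylor remainder is at most $(2nA^7)^{A^8}/(A^8)!\le e^{-A^8}$. Each Taylor polynomial, written in $z,\bar z$, has coefficient sum at most $e^{2nA^7}$. There are at most $(2A^7)^{2n}$ terms, and $|\hat\phi(\xi)|\le e^A$. Both claims follow. ∎

The next lemma says that a function with small moments is almost a sum of derivatives of compactly supported functions. Alexandrov and Rozenblum [4] used the exact one-variable version in their work on the finite-rank problem.

**Lemma 3.** *Let $P$ be large, $M\geq P$, and $1/4\le\rho\le1/2-1/P$. Every $\phi\in\mathcal G(M)$ supported in $\Delta_\rho$ can be written as*
$$
\phi=\sum_{j=1}^n\partial_jh_j+r,
$$
*where $h_j,r\in\mathcal G(CM)$ are supported in $\Delta_{\rho+1/P}$ and:*

**(a)** *$\|h_j\|_\infty\le P^C\|\phi\|_\infty$.*

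**(b)** *$\sup_\alpha|\int h_jz^\alpha\,dV|\le\sup_\alpha|\int\phi z^\alpha\,dV|$.*

**(c)** *If $\|\phi\|_\infty\le e^P$ and $\sup_\beta|\int\phi\bar z^\beta\,dV|\le e^{-P^6}$, then $\|r\|_\infty\le e^{-P^4}$.*

*By conjugation, the same holds with $\bar\partial_j$ in place of $\partial_j$ and with $z$ and $\bar z$ interchanged.*

*Proof.* Let $\mathcal C_j$ be convolution in the variable $z_j$ with $1/(\pi\bar z_j)$, the fundamental solution of $\partial_j$. With $\theta=\theta_{\rho,P}$, put
$$
F_j=\theta(z_j)\,\mathcal C_j,\qquad R_j=-(\partial\theta)(z_j)\,\mathcal C_j .
$$
If $\psi$ is supported in $|z_j|\le\rho$, then $\psi=\partial_jF_j\psi+R_j\psi$. The decomposition therefore holds with
$$
h_j=F_jR_{j-1}\cdots R_1\phi,\qquad r=R_n\cdots R_1\phi .
$$
The operator $\mathcal C_j$ commutes with derivatives and is bounded in the supremum norm on functions supported in $\Delta_{1/2}$. This gives (a) and membership in $\mathcal G(CM)$. The claim about supports is clear.

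For $\psi$ as above, $\mathcal C_j\psi$ is a series in $\bar z_j^{-1},\bar z_j^{-2},\dots$ on $|z_j|>\rho$. Also, $\partial\theta$ is $\bar z$ times a radial function. Hence $R_j\psi$ has only nonnegative angular frequencies in $z_j$. Integrating in $z_j$ alone, we find that $\int R_j\psi=\int\psi$ and, for $k\geq0$,
$$
\int(R_j\psi)\,z_j^{k+1}=0,\qquad \int(F_j\psi)\,z_j^k=-\frac1{k+1}\int\psi\,z_j^{k+1}.
$$
So $\int h_jz^\alpha\,dV$ equals either $0$ or $-(\alpha_j+1)^{-1}\int\phi\,z^\alpha z_j\,dV$. This proves (b).

For (c), put $\mu_\beta=\int\phi\bar z^\beta\,dV$. On the support of $r$ every $|z_j|$ is at least $\rho+\frac1{2P}$. Expanding the kernels gives
$$
\|r\|_\infty\le P^C\sum_\beta|\mu_\beta|\Big(\rho+\frac1{2P}\Big)^{-|\beta|}.
$$
Since $\rho\ge1/4$, the terms with $|\beta|\le P^6/2$ contribute at most $P^C(2/e)^{P^6}$. For the others we use $|\mu_\beta|\le e^P\rho^{|\beta|}$. They contribute at most
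$$
P^Ce^P\sum_{|\beta|>P^6/2}(1+1/P)^{-|\beta|}\le P^Ce^P(1+1/P)^{-P^6/4}.
$$
The total is at most $e^{-P^4}$ for large $P$. ∎

Call a finite-dimensional subspace $Y\subset H$ **$P$-tame** if
$$
\|y\|\le e^P|y|_1\qquad(y\in Y).
$$
On a tame space, every linear functional is given by a differential operator of controlled size.

**Lemma 4.** *Let $P$ be large and let $Y$ be $P$-tame. Then $\dim Y\le(2P+1)^n$. For every linear functional $\lambda$ on $Y$ of norm at most $e^P$ there is a differential operator $S$ such that, for each $y\in Y$, $Sy$ is the constant function $\lambda(y)$. The operators $S$ and $\partial_j\circ S$ have size at most $CP$.*

*Proof.* For $\zeta\in\Delta_2$, let $J_\zeta u$ be the Taylor polynomial of $u$ at $\zeta$ of degree $2P$. Since $|(z-\zeta)^\alpha|_1\le3^{|\alpha|}$, (2) gives
$$
|u-J_\zeta u|_1\le4^{-P}\sum_\alpha\frac{6^{|\alpha|}}{\alpha!}|\partial^\alpha u|_2\le C4^{-P}\|u\|\qquad(u\in H).\tag{9}
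$$
In particular, because $e<4$,
$$
|J_0y|_1\ge\tfrac12e^{-P}\|y\|\qquad(y\in Y).\tag{10}
$$
Thus $J_0$ is injective on $Y$, which gives the dimension bound.

Extend the coordinate functionals of an orthonormal basis of $Y$ to $\mathcal W$ by the Hahn–Banach theorem. This gives a projection $\Pi:\mathcal W\to Y$ with $\|\Pi u\|\le(2P+1)^ne^P|u|_1$. By (9), $\|y-\Pi J_\zeta y\|\le\frac12\|y\|$ for $y\in Y$. Hence $V_\zeta=(\Pi J_\zeta|_Y)^{-1}$ exists, has norm at most $2$, and is holomorphic in $\zeta$ in the interior of $\Delta_2$. Define
$$
(Su)(\zeta)=\lambda(V_\zeta\Pi J_\zeta u)=\sum_{|\alpha|\le2P}\frac{\lambda\big(V_\zeta\Pi[(z-\zeta)^\alpha]\big)}{\alpha!}\,\partial^\alpha u(\zeta).
$$
Then $Sy\equiv\lambda(y)$ for $y\in Y$. The coefficients are holomorphic and bounded by $e^{CP}$ in the interior of $\Delta_2$. Cauchy's estimates give the size bounds. ∎

## 5. The inductive step

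For a closed subspace $X\subset H$, put
$$
\delta(g,X)=\sup\big\{|[g](u,z^\beta)|,\ |[g](z^\beta,u)|\ :\ u\in X,\ \|u\|\le1,\ \beta\in\mathbb N_0^n\big\}.
$$
This is a seminorm in $g$, and $\delta(\bar g,X)=\delta(g,X)$. For $u\in X$ and $v\in\mathcal W$, both $|[g](u,v)|$ and $|[g](v,u)|$ are at most $\delta(g,X)\|u\|\,|v|_1$. If $\pi_X$ is the orthogonal projection onto $X$, it follows that
$$
\|A_g\pi_X\|+\|\pi_XA_g\|\le C\,\delta(g,X).\tag{11}
$$

**Proposition 5.** *There are integers $a\ge9$ and $P_0$, depending only on $n$ and $H$, with the following property. Suppose that*
$$
P_0\le P\le M,\qquad M^a\le Q\le e^P,\qquad \tfrac14\le\rho\le\tfrac12-\tfrac4P .
$$
*Let $Y$ be $P$-tame. Let $g\in\mathcal G(M)$ be supported in $\Delta_\rho$, with*
$$
\|g\|_\infty\le2,\qquad\delta(g,Y)\le e^{-P^7}.
$$
*Then there are $g'\in\mathcal G(Q^a)$ supported in $\Delta_{\rho+4/P}$ and an $M^a$-tame space $Y'\perp Y$ such that*
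$$
\|D^\gamma(g'-g)\|_\infty\le e^{-P}\quad(|\gamma|\le P),\qquad \delta(g',Y'^\perp)\le e^{-Q}.
$$
*If $g$ is real-valued, $g'$ can be taken real-valued.*

The essential point is that the tameness bound $M^a$ does not depend on the accuracy $Q$.

*Proof.* None of the constants $C$ below depends on $a$ or $Q$. We take $a$ large enough that each of the finitely many expressions $M^C$ that occur is at most $M^a/2$, and we take $P_0$ large. Put $\sigma=\rho+3/P$. All forms are defined on $\mathcal W\times\mathcal W$.

Call a form $E$ **negligible** if, for some integer $k$ with $P\le k\le Q/2$,
$$
E(u,v)=\sum_{|\alpha|,|\beta|\le k}[b_{\alpha\beta}](\partial^\alpha u,\partial^\beta v),\qquad \sum\|b_{\alpha\beta}\|_\infty\le e^{-k^3},
$$
where the $b_{\alpha\beta}$ are measurable and supported in $\Delta_\sigma$.

If $L,L'$ have size at most $k$, the coefficient norms of the form $[r](Lu,L'v)$ sum to at most $e^{2k}\|r\|_\infty$. In particular:

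> $(\ast)$ A sum of at most $P^C$ forms $[r](Lu,L'v)$ is negligible if each $r$ is supported in $\Delta_\sigma$, $\|r\|_\infty\le e^{-P^4}$, and $L,L'$ have size at most $CP$.

**Step 1: factoring through operators that annihilate $Y$.**

Let $(y_\nu)$ be an orthonormal basis of $Y$. Lemma 4 gives operators $S_\nu$ with $S_\nu y\equiv\langle y,y_\nu\rangle$ for $y\in Y$. Put
$$
L_0u=u-\sum_\nu y_\nu S_\nu u .
$$
The operators $L_0$ and $\partial_j\circ S_\nu$ annihilate $Y$ and have size at most $CP$. Substituting in both arguments gives
$$
\begin{aligned}
[g](u,v)={}&[g](L_0u,L_0v)+\sum_\nu[gy_\nu](S_\nu u,L_0v)\\
&+\sum_\mu[g\bar y_\mu](L_0u,S_\mu v)+\sum_{\nu,\mu}[gy_\nu\bar y_\mu](S_\nu u,S_\mu v).
\end{aligned}
$$
All symbols here belong to $\mathcal G(CM)$ and are bounded by $C$.

By the hypothesis on $\delta(g,Y)$, the integrals of $gy_\nu$ and $gy_\nu\bar y_\mu$ against any $\bar z^\beta$ have modulus at most $Ce^{-P^7}\le e^{-P^6}$. The same holds for the integrals of $g\bar y_\mu$ and $gy_\nu\bar y_\mu$ against any $z^\beta$. Lemma 3 therefore yields decompositions of the types
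$$
gy_\nu=\sum_j\partial_jh_j+r,\qquad
g\bar y_\mu=\sum_l\bar\partial_lh_l+r,\qquad
gy_\nu\bar y_\mu=\sum_{j,l}\partial_j\bar\partial_lh_{jl}+\sum_j\partial_jr_j+r,
$$
with different functions in each. For the third, we apply Lemma 3 and then apply its conjugate version to each resulting $h_j$. Parts (a) and (b) supply the hypotheses of (c) for this second application. All the remainders are bounded by $e^{-P^4}$.

Integrating by parts with (3), we obtain
$$
[g](u,v)=\sum_i[h_i](L_iu,L_i'v)+E_1(u,v).\tag{12}
$$
The sum has at most $P^C$ terms. The operators $L_i,L_i'$ annihilate $Y$ and have size at most $CP$. Each $h_i\in\mathcal G(CM)$ is supported in $\Delta_{\rho+2/P}$ and is bounded by $P^C$. The form $E_1$ is negligible by $(\ast)$.

**Step 2: inserting the cutoff.**

Take $G$, $\Lambda$ and $\ell_c^\pm$ from Lemma 1 with
$$
N=P^6,\qquad m=Q^2\le e^{2P}.
$$
By Lemma 1(a), $|G-1|\le2ne^{2P}e^{-P^5}$ on $\Delta_{\rho+2/P}$. Apply Lemma 2 to $h_i$ with $A=M^5$, obtaining a polynomial $\chi_i$. The function $h_i-\chi_iG$ is supported in $\Delta_\sigma$, and there
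$$
|h_i-\chi_iG|\le|h_i|\,|1-G|+|h_i-\chi_i|\le e^{-P^4}.
$$
By $(\ast)$, replacing each $h_i$ by $\chi_iG$ in (12) produces a negligible error $E_2$.

Write $\chi_i=\sum_\beta\chi_{i\beta}(z)\bar z^\beta$ with holomorphic polynomials $\chi_{i\beta}$. Then
$$
[\chi_iG](L_iu,L_i'v)=\sum_\beta[G](\chi_{i\beta}L_iu,\ z^\beta L_i'v).
$$
After relabelling,
$$
[g](u,v)=\sum_{b\in I}[G](K_b^+u,K_b^-v)+E_1(u,v)+E_2(u,v).\tag{13}
$$
Here $|I|\le M^C$, and the operators $K_b^\pm$ annihilate $Y$ and have size at most $M^C$. Lemma 1(b) and the bound $m\le e^{2P}$ give
$$
|\ell_c^\pm(u)|\le e^{M^C}|u|_{3/4}.\tag{14}
$$

**Step 3: making the functionals quantitatively independent.**

The functionals $\ell_c^\pm\circ K_b^\pm$ might be almost linearly dependent, which would prevent a tameness estimate. We remove this possibility by a small perturbation.

Enumerate the triples $(b,\pm,c)\in I\times\{+,-\}\times\Lambda$ by $\iota=1,\dots,d$, so that $d\le M^C$. Put $p_\iota=z_1^{2P+\iota}$, and let $Z$ be the span of these monomials.

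Let $x=y+p$ with $y\in Y$ and $p\in Z$. Then $J_0x=J_0y$, where $J_0$ is truncation to degree $2P$. By (10) and (2),
$$
\|y\|\le2e^P|x|_1,\qquad |p|_1\le Ce^P|x|_1 .
$$
By (1), $\|p_\iota\|\le e^{M^C}$. Hence the sum $Y+Z$ is direct and $M^C$-tame. The functional that sends $x$ to the coefficient of $p_\iota$ in $p$ has norm at most $Ce^P$. Lemma 4, applied to $Y+Z$, gives operators $W_\iota$ of size at most $M^C$ with
$$
W_\iota Y=0,\qquad W_\iota\, p_{\iota'}\equiv\delta_{\iota\iota'} .
$$

For $\tau\in\mathbb C$ define
$$
\widetilde K_b^\pm=K_b^\pm+\tau\sum_{c\in\Lambda}z^c\,W_{(b,\pm,c)},\qquad
\lambda_{(b,\pm,c)}=\ell_c^\pm\circ\widetilde K_b^\pm,
$$
$$
B(u,v)=\sum_{b\in I}[G](\widetilde K_b^+u,\widetilde K_b^-v).
$$
Every $\lambda_\iota$ annihilates $Y$.

Choose an integer $k\le M^C$ that bounds $P$, $d$, and the sizes of all the operators $K_b^\pm$ and $\sum_cz^cW_{(b,\pm,c)}$. Suppose that $|\tau|=e^{-2k^3}$. The difference $E_3$ between the sum in (13) and $B$ has coefficient norms summing to at most $3d|\tau|e^{2k}\le e^{-k^3}$. So $E_3$ is negligible, and
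$$
[g]=B+E_1+E_2+E_3 .\tag{15}
$$
By (4) and (14),
$$
|\widetilde K_b^\pm u|_{3/4}\le e^{M^C}|u|_1,\qquad|\lambda_\iota(u)|\le e^{M^C}|u|_1 .\tag{16}
$$

By Lemma 1(b), the $d\times d$ matrix $\big(\lambda_\iota(p_{\iota'})\big)$ equals $X+\tau\,\mathrm{Id}$, where $X$ does not depend on $\tau$. Its determinant is a monic polynomial of degree $d$ in $\tau$. By Cauchy's estimate we can fix $\tau$ on the circle $|\tau|=e^{-2k^3}$ so that
$$
|\det(X+\tau\,\mathrm{Id})|\ge e^{-2k^3d}.
$$
By (16) and Cramer's rule, the entries of $(X+\tau\,\mathrm{Id})^{-1}$ are then bounded by $e^{M^C}$.

**Step 4: the space $Y'$.**

Let $Y'$ be the span of the vectors in $H$ that represent the functionals $\lambda_\iota|_H$. Then $Y'\perp Y$.

Let $y\in Y'$, and write $\langle u,y\rangle=\sum_\iota s_\iota\lambda_\iota(u)$ for $u\in H$. Testing on the monomials $p_{\iota'}$ and inverting the matrix gives
$$
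\sum_\iota|s_\iota|\le e^{M^C}\max_{\iota'}|\langle p_{\iota'},y\rangle|\le e^{M^C}\|y\| .
$$
Testing on $u=y$ and using (16) gives $\|y\|^2\le e^{M^C}\|y\|\,|y|_1$. Thus $Y'$ is $M^a$-tame.

If $u\in Y'^\perp$, then $\ell_c^\pm(\widetilde K_b^\pm u)=0$ for all $b$, all $c$ and both signs. Lemma 1(c) and (16) give
$$
|B(u,v)|+|B(v,u)|\le e^{M^C}(2/3)^{Q^2}|u|_1|v|_1\le e^{-2Q}|u|_1|v|_1
\qquad(u\in Y'^\perp,\ v\in\mathcal W).\tag{17}
$$

**Step 5: absorbing the errors into the symbol.**

We claim that for every negligible form $E$ there is $\omega\in\mathcal G(Q^8)$, supported in $\Delta_{\sigma+1/P}$, such that
$$
\|D^\gamma\omega\|_\infty\le e^{-2P}\quad(|\gamma|\le P),\qquad
|E(u,v)-[\omega](u,v)|\le e^{-2Q}|u|_1|v|_1 .\tag{18}
$$

Let $k$ and $b_{\alpha\beta}$ be as in the definition of negligibility. Then $E(u,v)=\mathcal E(u\bar v)$, where
$$
\mathcal E(\phi)=\sum_{\alpha,\beta}\int b_{\alpha\beta}\,\partial^\alpha\bar\partial^\beta\phi\,dV .
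$$
The numbers $c_\xi=\mathcal E(e^{i\xi\cdot x})$ satisfy $|c_\xi|\le e^{-k^3}(1+|\xi|)^{2k}$. Put $\Theta(z)=\prod_j\theta_{\sigma,P}(z_j)$ and
$$
\omega(x)=(2\pi)^{-2n}\,\Theta(x)\sum_{|\xi|<Q^7}c_\xi\, e^{-i\xi\cdot x}.
$$
Leibniz's rule gives
$$
\|D^\gamma\omega\|_\infty\le e^{-k^3}\,Q^{14(k+n)}\,Q^{8|\gamma|}\,(|\gamma|!)^2 .
$$
Since $\log Q\le P\le k$, this shows that $\omega\in\mathcal G(Q^8)$. For $|\gamma|\le P$ the right side is at most $e^{-k^3+Ck^2}\le e^{-2P}$.

If $|u|_1,|v|_1\le1$, then $\phi=\Theta u\bar v$ belongs to $\mathcal G(CP)\subset\mathcal G(Q)$ and equals $u\bar v$ near $\Delta_\sigma$. Therefore
$$
E(u,v)-[\omega](u,v)=\sum_{|\xi|\ge Q^7}c_\xi\,\hat\phi(\xi).
$$
Since $2k\le Q$, (8) bounds this by $e^{-2Q}$. This proves (18).

Apply the claim to $E_1,E_2,E_3$, and put $g'=g-\omega_1-\omega_2-\omega_3$. Then $g'\in\mathcal G(Q^9)$, and $g'$ satisfies the required support and derivative bounds. By (15) and (18),
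$$
|[g'](u,v)-B(u,v)|\le3e^{-2Q}|u|_1|v|_1 .
$$
Together with (17) and (2), this gives $\delta(g',Y'^\perp)\le Ce^{-2Q}\le e^{-Q}$.

If $g$ is real-valued, replace $g'$ by $\operatorname{Re}g'$. This preserves every conclusion. ∎

## 6. Proof of Theorem B

Let $\Delta$ be the interior of $\Delta_{1/4}$. After multiplying $\varphi$ by a positive constant and convolving it with a narrow Gevrey bump function, we may assume that $\|\varphi\|_\infty\le1$ and that $\varphi\in\mathcal G(M_0)$ for some $M_0$.

Let $a$ be as in Proposition 5 and put $\kappa=7a^2$. Let $t$ be an integer, sufficiently large in terms of $n$, $H$, $M_0$ and $\varepsilon$. Define
$$
Q_j=t^{\kappa^j}\quad(j\ge0),\qquad P_j=Q_{j-2}^{\,a^2}\quad(j\ge2),\qquad
\rho_j=\frac14+\sum_{2\le i<j}\frac4{P_i}.
$$
For large $t$, every $\rho_j$ is less than $1/2$, and $\sum_je^{-P_j}<\min(\varepsilon,1/2)$.

**Initial data.** Fix a function $\psi\in\mathcal G(C)$ supported in $\Delta_{1/4}$, with $0\le\psi\le1=\psi(0)$. Put
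$$
g_1=\varphi,\qquad g_2(z)=\psi(z)\cos\big(Q_2^7\operatorname{Re}z_1\big),\qquad Y_2=\{0\}.
$$
Then $g_1\in\mathcal G(Q_1^a)$ and $g_2\in\mathcal G(Q_2^a)$. If $|u|_1,|v|_1\le1$, then $\psi u\bar v\in\mathcal G(Q_2)$, so (8) gives $|[g_2](u,v)|\le Ce^{-2Q_2}$. Hence $\delta(g_2,H)\le e^{-Q_2}$.

**Induction.** We construct $g_j$ and $Y_j$ for $j\ge3$ so that:

1. $g_j\in\mathcal G(Q_j^a)$ is supported in $\Delta_{\rho_j}$, and $Y_j$ is $P_j$-tame.
2. $\delta(g_j,Y_j^\perp)\le e^{-Q_j}$.
3. $Y_j\perp Y_{j-1}$.
4. $\|D^\gamma(g_j-g_{j-2})\|_\infty\le e^{-P_{j-1}}$ for $|\gamma|\le P_{j-1}$, and $g_j$ is real-valued if $g_{j-2}$ is.

Properties 1 and 2 already hold for $j=2$. At stage $j\geq3$, apply Proposition 5 with
$$
g=g_{j-2},\quad Y=Y_{j-1},\quad P=P_{j-1},\quad M=Q_{j-2}^{\,a},\quad Q=Q_j,\quad\rho=\rho_{j-1}.
$$
We check its hypotheses. Since $Q_{j-2}=P^7$, we have $P\le M$ and
$$
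M^a=P_j\le Q_j=P^{7\kappa^2}\le e^P,
$$
for all $j$ at once when $t$ is large. Also $\rho+4/P=\rho_j<1/2$. Property 4 at the earlier stages gives $\|g_{j-2}\|_\infty\le2$.

The condition on $\delta$ is trivial for $j=3$, since $Y_2=\{0\}$. For $j\ge4$, properties 2 and 3 give
$$
\delta(g_{j-2},Y_{j-1})\le\delta(g_{j-2},Y_{j-2}^\perp)\le e^{-Q_{j-2}}=e^{-P^7}.
$$
The proposition therefore applies, and $g_j=g'$, $Y_j=Y'$ satisfy properties 1–4.

**The limit.** By property 4, the limits
$$
f=\lim_{j\to\infty}g_{2j+1},\qquad g=\lim_{j\to\infty}g_{2j}
$$
exist in $C^k$ for every $k$. They are smooth and supported in $\Delta_{1/2}\subset U$. We have $\|f-\varphi\|_\infty<\varepsilon$. The function $g$ is real-valued, and $g(0)>1/2$ because $g_2(0)=1$. If $\varphi$ is real-valued, so is $f$.

Write $A_j=A_{g_j}$, and let $\pi_j$ be the orthogonal projection onto $Y_j$. For symbols supported in $\Delta_{1/2}$ we have $\|A_h\|\le C\|h\|_\infty$. So the $A_j$ are uniformly bounded, and $A_{2j+1}\to A_f$, $A_{2j}\to A_g$ in norm. By (11) and property 2,
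$$
\|A_j(1-\pi_j)\|+\|(1-\pi_j)A_j\|\le Ce^{-Q_j}.
$$
If $i,j\ge2$ and $|i-j|=1$, then $\pi_i\pi_j=0$ by property 3, and so
$$
A_iA_j=A_i(1-\pi_i)A_j+A_i\pi_i(1-\pi_j)A_j .
$$
Thus $\|A_iA_j\|\le C(e^{-Q_i}+e^{-Q_j})$. Letting $i,j\to\infty$ with $|i-j|=1$, first with $i$ odd and then with $i$ even, we obtain
$$
A_fA_g=A_gA_f=0 .
$$
This proves Theorem B, and with it Theorem A. ∎

## References

1. P. Ahern and Ž. Čučković, *A theorem of Brown–Halmos type for Bergman space Toeplitz operators*, J. Funct. Anal. 187 (2001), 200–210.
2. P. Ahern and Ž. Čučković, *Some examples related to the Brown–Halmos theorem for the Bergman space*, Acta Sci. Math. (Szeged) 70 (2004), 373–378.
3. A. Aleman and D. Vukotić, *Zero products of Toeplitz operators*, Duke Math. J. 148 (2009), 373–403.
4. A. Alexandrov and G. Rozenblum, *Finite rank Toeplitz operators: some extensions of D. Luecking's theorem*, arXiv:0805.2693.
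5. W. Bauer and T. Le, *Algebraic properties and the finite rank problem for Toeplitz operators on the Segal–Bargmann space*, J. Funct. Anal. 261 (2011), 2617–2640.
6. A. Brown and P. R. Halmos, *Algebraic properties of Toeplitz operators*, J. Reine Angew. Math. 213 (1964), 89–102.
7. G. Cao, L. He, J. Li and M. Shen, *Boundedness criterion for integral operators on the fractional Fock–Sobolev spaces*, arXiv:2101.03535.
8. M. Çelik and Y. E. Zeytuncu, *Nilpotent Toeplitz operators on Reinhardt domains*, arXiv:1411.5884.
9. T. Le, *A refined Luecking's theorem and finite-rank products of Toeplitz operators*, arXiv:0802.3925.
10. I. Louhichi and N. V. Rao, *Bicommutants of Toeplitz operators*, Arch. Math. 91 (2008), 256–264.
11. D. H. Luecking, *Finite rank Toeplitz operators on the Bergman space*, Proc. Amer. Math. Soc. 136 (2008), 1717–1723.
12. J. Qin, *Zero-product problem for Toeplitz operators on the Fock space*, arXiv:2609.20555.
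13. J. Qin, *Twisted convolution with conic support and the parabolic algebra*, arXiv:2611.12631.
14. J. Wang and X. Zhao, *Zero products of Toeplitz operators with harmonic symbols on the Bergman space of the unit ball*, arXiv:2610.26139.
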